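\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{construction}{Construction}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}

\begin{document}
\title{Hitting Times for Perfect Matchings in Dirac hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $H$ be a $k$-uniform hypergraph whose relative minimum $d$-degree exceeds the threshold for perfect matchings by a fixed $\varepsilon>0$, and reveal its edges in random order. We prove that with high probability a perfect matching appears at the very step at which the last isolated vertex disappears. The same holds in every dense hypergraph that keeps a perfect matching after small deletions of vertices and edges. We deduce this from a result on sparser subgraphs: if every vertex picks a bounded number of its edges at random, then with high probability the picked edges contain a perfect matching. We also obtain the sharp threshold for clique factors in random subgraphs of Hajnal--Szemer\'edi graphs.
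\end{abstract}

\section{Introduction and Notation}

Throughout, $k\ge3$ is fixed and $H$ is a $k$-uniform hypergraph ($k$-graph) on a set $V$ of $n\in k\mathbb Z$ vertices. We write $\deg(v)$ for the number of edges of $H$ at $v$, and $\delta_d(H)$ for the least number of edges containing a $d$-set. The \emph{link} of $v$ is the family of $(k-1)$-sets that form an edge with $v$. A set $X\subset V$ is \emph{matchable} if it can be partitioned into edges of $H$. For a hypergraph $F$, we obtain $F-X$ by deleting the vertices in $X$, and $F\setminus E$ by deleting the edges in $E$. An event holds \emph{whp} if its probability tends to $1$ as $n\to\infty$, uniformly over the hypergraphs under consideration. Logarithms are natural.

We consider three random subgraphs of $H$. In $H_p$ each edge is kept independently with probability $p$. In $H(C\text{-out})$ each vertex independently picks $C$ of its edges uniformly at random, and all picked edges are kept. Finally, reveal the edges of $H$ in a uniformly random order and stop as soon as no vertex is isolated. The revealed edges form $H_{\rm hit}$.

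\begin{definition}
For $1\le d<k$, let $m_d(k,n)$ be the least $m$ for which $\delta_d(H)\ge m$ forces a perfect matching, and put $\mu_d(k)=\limsup_{n\in k\mathbb Z} m_d(k,n)/\binom{n-d}{k-d}$.
\end{definition}

R\"odl, Ruci\'nski and Szemer\'edi \cite{RRS} determined $m_{k-1}(k,n)$ for large $n$. H\`an, Person and Schacht \cite{HPS} conjectured that
\[
\mu_d(k)=\max\left\{\frac12,\;1-\left(1-\frac1k\right)^{k-d}\right\},
\]
and Khan \cite{Khan} proved that $m_1(4,n)=\binom{n-1}3-\binom{3n/4}3+1$ for large $n$. The conjecture has now been settled through the proofs of Feige's inequality \cite{FHW,NW}. See \cite{MS} for an exposition and \cite{Exact} for exact values.

There is a second classical reason for a hypergraph to have a perfect matching, namely that it is random. Answering a question of Shamir, Johansson, Kahn and Vu \cite{JKV} showed that for the complete $k$-graph $H$ the threshold in $H_p$ has order $\log n/n^{k-1}$. Kahn \cite{K1,K2} found the constant and then proved that, for complete $H$, already $H_{\rm hit}$ has a perfect matching whp. Devlin and Kahn \cite{DK} recorded the conjecture that $H(C\text{-out})$ has one for complete $H$ and some constant $C=C(k)$, and proved its fractional relaxation.

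The two lines of work were joined by Kang, Kelly, K\"uhn, Osthus and Pfenninger \cite{KKKOP} and by Pham, Sah, Sawhney and Simkin \cite{PSSS}. They showed that above the degree threshold $H_p$ has a perfect matching whp once $p\ge K\log n/n^{k-1}$, where $K$ is a large constant. Their proofs use the spread theorem of \cite{FKNP}, which loses a constant factor. For graphs a hitting time theorem is known, even for Hamilton cycles \cite{TJ}. Our main result is the hitting time theorem for hypergraphs.

\begin{theorem}\label{dirac}
Let $1\le d<k$ and $\varepsilon>0$. If $\delta_d(H)\ge(\mu_d(k)+\varepsilon)\binom{n-d}{k-d}$, then whp $H_{\rm hit}$ has a perfect matching.
\end{theorem}

We do not use the value of $\mu_d(k)$. The degree condition enters only through the following property.

\begin{definition}
$H$ is \emph{$\varepsilon$-resilient} if $(H\setminus E)-X$ has a perfect matching whenever $E\subset E(H)$ has maximum vertex degree at most $\varepsilon n^{k-1}$, and $X\subset V$ satisfies $|X|\le\varepsilon n$ and $|X|\in k\mathbb Z$.
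\end{definition}

\begin{theorem}\label{main}
For every $k\ge3$ and $\varepsilon>0$ there is a constant $C$ such that for every $\varepsilon$-resilient $k$-graph $H$,
\begin{enumerate}
\item[(i)] whp $H(C\text{\rm-out})$ has a perfect matching;
\item[(ii)] whp $H_{\rm hit}$ has a perfect matching.
\end{enumerate}
\end{theorem}

For complete $H$, part (i) is the conjecture from \cite{DK} and part (ii) is Kahn's theorem, on which our proof does not rely. By (ii), for every $p$ the probability that $H_p$ has a perfect matching is within $o(1)$ of the probability that it has no isolated vertex. So the sharp threshold is the number $p^*(H)$ defined by
\[
\sum_{v\in V}e^{-p^*(H)\deg(v)}=1 .
\]
We also get the following statement about graphs. The order of magnitude of this threshold was found in \cite{ABC} for triangles and in \cite{PSSS} for all $k$.

\begin{corollary}\label{cliques}
Let $\varepsilon,\eta>0$, let $\Gamma$ be a graph on $n\in k\mathbb Z$ vertices with minimum degree at least $(1-1/k+\varepsilon)n$, and let $H$ be the $k$-graph of its $k$-cliques. If $p^{\binom k2}\ge(1+\eta)p^*(H)$, then whp $\Gamma_p$ has a $K_k$-factor. If $p^{\binom k2}\le(1-\eta)p^*(H)$, then whp it has none.
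\end{corollary}

Some slack in the degree condition of Theorem \ref{dirac} is necessary, as a small change to the extremal example of \cite{HPS,Khan} shows.

\begin{construction}
Let $V=A\cup B$ be a partition with $|A|=n/4-1$. Take all $4$-sets meeting $A$, and add $\lceil|B|/4\rceil$ edges inside $B$ that cover $B$.
\end{construction}

\noindent This $4$-graph has $\delta_1\ge m_1(4,n)$, and each of its perfect matchings uses one of the added edges. Whp $H_{\rm hit}$ has only $O(n\log n)$ edges and contains none of them.

\subsection{Outline of the proof}

Section \ref{tools} extracts from resilience an evenly spread fractional perfect matching and many absorbers. In Section \ref{aux} we define a random subgraph $G$ of $H(C\text{-out})$. A matching of $G$ that misses $u$ vertices gets weight $e^{-tu}$, and $Z(G)$ is the total weight. For moderate $t$, the random greedy algorithm shows that $\log Z(G)$ is nearly as large as the number of edges permits. As long as this is so, almost every edge of $G$ lies in a fair share of the matchings. We show that then, with an exponentially small probability of error, the vertices of almost any edge of $H$ can be deleted from $G$ at a small cost in $Z$.

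In Section \ref{out} we use this to cover any $k$ given vertices, the \emph{holes}. We first try to absorb the holes with random edges. If this fails we cover them by force, which displaces some edges and creates new holes. Failure is so rare that the holes die out. Hence few vertices are missed, $\log Z(G)$ hardly drops as $t$ grows, and we can raise $t$ until only perfect matchings matter. Section \ref{hit} deduces the remaining results.

The comparison of edges with arbitrary $k$-sets by means of entropy, and the moving of uncovered vertices, are ideas of \cite{JKV,K1}. The new ingredients are the error bound in Lemma \ref{flex}, which holds at bounded average degree, the branching procedure, and the integration over $t$.

\section{Main tools}\label{tools}

We use the inequalities of Chernoff, Azuma, McDiarmid, Harris and Janson in their standard forms \cite{JLR}, and the next two results. Unless we say otherwise, constants implicit in $O(\cdot)$ and $\Omega(\cdot)$ depend only on $k$ and $\varepsilon$, and $n$ is large.

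\begin{lemma}[Daykin and H\"aggkvist \cite{DH}]\label{DH}
An $r$-graph on $n\in r\mathbb Z$ vertices with minimum vertex degree at least $(1-1/r)\binom{n-1}{r-1}$ has a perfect matching.
\end{lemma}

\begin{lemma}[Riordan \cite{Ri} for $k\ge4$, Heckel \cite{He} for $k=3$]\label{coupling}
There is $c=c(k)>0$ such that for $p\le n^{-2/k+c}$ one can couple $G(n,p)$ with a binomial random $k$-graph of edge probability $(1-o(1))p^{\binom k2}$ so that whp every edge of the $k$-graph spans a clique in $G(n,p)$.
\end{lemma}

\begin{fact}\label{paths}
For every $c>0$ there is $c'>0$ such that a graph with at most $n$ vertices and at least $cn^2$ edges has a set of at least $c'n$ vertices, any two of which are joined by at least $c'n^3$ paths of length four.
\end{fact}

\noindent Indeed, the regularity lemma gives a regular pair $(A,B)$ of linear size whose density is much larger than the regularity parameter. Take the vertices of $A$ with typical degree into $B$. For any two of them, most vertices of $A$ have linearly many neighbors in each of their two neighborhoods.

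The next lemma uses a sampling argument in the manner of Lang \cite{La}.

\begin{lemma}\label{sampling}
Let $r\in k\mathbb Z$ be fixed. Suppose that for each $v\in V$ a uniformly random $r$-set containing $v$ is matchable with probability at least $1-1/(4r)$. Then $H$ is $\varepsilon$-resilient for some $\varepsilon=\varepsilon(r)>0$.
\end{lemma}

\begin{proof}
Let $E$ and $X$ be as in the definition, and put $H'=(H\setminus E)-X$. For small $\varepsilon$, a random $r$-set through $v\notin X$ meets $X$ or contains an edge of $E$ with probability at most $1/(4r)$. So every vertex of $H'$ lies in at least $(1-1/(2r))\binom{n-1}{r-1}$ sets of size $r$ that are matchable in $H'$. Set aside fewer than $r/k$ disjoint edges of $H'$ so that the number of remaining vertices is divisible by $r$. Now apply Lemma \ref{DH} to the $r$-graph of the remaining matchable $r$-sets.
\end{proof}

An $\varepsilon$-resilient $k$-graph has $\delta_1(H)>\varepsilon n^{k-1}$, since otherwise we could delete all edges at a vertex. Part (b) of the following lemma is an instance of lattice-based absorption \cite{RRS,LM,KM,Han}.

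\begin{lemma}\label{host}
There are $a>0$ and an integer $q\ge1$, depending only on $k$ and $\varepsilon$, such that every $\varepsilon$-resilient $H$ has a probability distribution $\pi$ on its edges with the following properties.
\begin{enumerate}
\item[(a)] Every edge $e$ has $an^{-k}\le\pi(e)\le a^{-1}n^{-k}$, and every vertex lies in a $\pi$-random edge with probability exactly $k/n$.
\item[(b)] Let $Y=\{y_1,\dots,y_k\}$ be a $k$-set. Choose $f_1,\dots,f_{k+q}$ independently, where $f_i$ is uniform among the edges at $y_i$ for $i\le k$ and has law $\pi$ for $i>k$. With probability at least $a$, these edges are disjoint and $\bigcup_i f_i\setminus Y$ is matchable.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Greedily partition $E(H)$ into $O(n^{k-1})$ matchings, each covering at most $\varepsilon n$ vertices. Divide them into $O(1)$ batches of at most $\varepsilon n^{k-1}$ matchings. By resilience we can extend the matchings of a batch, one at a time, to perfect matchings so that no edge is used in two extensions in that batch. Altogether each edge lies in at least one and at most $O(1)$ of the perfect matchings. Let $\pi(e)$ be proportional to this number.

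(b) Put $z=\lceil2/\varepsilon\rceil$. Join two vertices if their links have at least $n^{k-1}/z^2$ common members. By inclusion--exclusion the resulting graph has no independent set of size $z$. By Tur\'an's theorem any $\varepsilon n/8$ vertices span $\Omega(n^2)$ of its edges. Repeated use of Fact \ref{paths} gives a partition $V_0,V_1,\dots,V_r$ of $V$ with $|V_0|\le\varepsilon n/8$, such that for $i\ge1$ we have $|V_i|=\Omega(n)$ and any two vertices $u,u'\in V_i$ are joined by $\Omega(n^3)$ paths $u=w_0,w_1,\dots,w_4=u'$. For such a path choose disjoint sets $S_1,\dots,S_4$ avoiding it, with $S_j$ in the links of both $w_{j-1}$ and $w_j$. The set $\{w_1,w_2,w_3\}\cup S_1\cup\dots\cup S_4$ becomes matchable when we add either $u$ or $u'$. We call it a \emph{connector} for $u,u'$. There are $\Omega(n^{4k-1})$ of them.

The \emph{type} of a set $S$ disjoint from $V_0$ is the vector $(|S\cap V_i|)_{i=1}^r$. A type is \emph{frequent} if at least $\nu n^k$ edges have it, where $\nu=\Omega(1)$ is small. Let $X_0$ consist of $V_0$, the vertices lying in more than $\varepsilon n^{k-1}$ edges of infrequent type, and fewer than $k$ further vertices chosen so that $k$ divides $|X_0|$. For small $\nu$ we have $|X_0|\le\varepsilon n/2$, and $X_0$ contains at most half of each $V_i$ with $i\ge1$.

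Let $\mathbf b$ be any type with coordinate sum $k(k-1)$, and take $B\subset V\setminus X_0$ of type $\mathbf b$. By resilience both $H-X_0$ and $H-X_0-B$ have perfect matchings using only frequent types. Subtracting, we see that $\mathbf b$ is an integer combination of frequent types. There are only $O(1)$ possibilities for $r$, $\mathbf b$ and the set of frequent types, so the coefficients may be taken to be $O(1)$.

The link of each $y_i$ has $\Omega(n^{k-1})$ members of one and the same type. Choose $f_i\ni y_i$ with $f_i\setminus\{y_i\}$ of this type. By the previous paragraph we can choose matchings $I,I'$ of bounded size, with prescribed frequent types, such that
\[
A=V(I)\cup\bigcup_{i\le k}(f_i\setminus\{y_i\})
\]
has the same type as $V(I')$. Pair each $u\in A$ with a vertex $u'\in V(I')$ of the same class, and choose a connector $X_u$ for $u,u'$. Make all choices disjoint. This gives $\Omega(n^{|X|})$ sets $X=A\cup V(I')\cup\bigcup_uX_u$.

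Each such $X$ is matchable, using $I'$ and the sets $X_u\cup\{u\}$. Also $X\cup Y$ has a perfect matching containing $f_1,\dots,f_k$, using $I$ and the sets $X_u\cup\{u'\}$. By adding arbitrary disjoint edges to $X$ we may assume that this matching has exactly $k+q$ edges, where $q$ depends only on $k$ and $\varepsilon$. The random tuple in (b) lists it with probability $\Omega(n^{-|X|})$. Summing over $X$ proves (b).
\end{proof}

We call the random tuple in (b) a \emph{trial for $Y$}. We put $b=k+q-1$, so that $\bigcup_if_i\setminus Y$ has $kb$ vertices when the $f_i$ are disjoint.

\section{Auxiliary results}\label{aux}

In this section and the next, $H$ is $\varepsilon$-resilient and $\pi,a,q$ are given by Lemma \ref{host}. Choose constants, with $\ell$ an integer, such that
\[
1/n\ll1/\ell\ll\delta\ll\zeta\ll\theta\ll a,\,1/q,\,\varepsilon,\,1/k,
\]
that is, each is sufficiently small in terms of those to its right. Put
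\[
D=\ell^{3k},\qquad \rho=\frac1{kD^2},\qquad m=\frac{Dn}k,\qquad \Lambda=\frac nk(\log D-k+1).
\]
Let $\pi_v$ be $\pi$ conditioned on containing $v$. Then $\sum_v\pi_v=n\pi$.

We define a random multi-hypergraph $G$ on $V$. Each vertex $v$ has $\ell$ \emph{local slots} and $D^3$ \emph{global slots}, all filled independently. A local slot holds a uniformly random edge of $H$ at $v$. A global slot holds an edge with law $\pi_v$ with probability $\rho$, and is empty otherwise. Edges in different slots count as different edges of $G$. The expected number of global edges is $m$.

Since $\rho\pi_v(e)\le1/\deg(v)$, a global slot can be simulated by drawing a uniform edge at $v$ and possibly discarding it. So $G$ can be coupled to lie inside $H(C\text{-out})$ with $C=\ell+D^3$. For Theorem \ref{main}(i) it therefore suffices to show that whp $G$ has a perfect matching.

For a multi-hypergraph $F$ with $V(F)\subset V$ and for $t\ge0$, let
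\[
Z(F)=Z_t(F)=\sum_Me^{-t\,u(M)},\qquad u(M)=|V(F)|-k|M|,
\]
where $M$ runs over all matchings of $F$. A \emph{random matching} of $F$ is chosen with probability proportional to its term in this sum. It contains a given edge $e$ with probability $Z(F-e)/Z(F)$, which we call the \emph{share} of $e$. Recall that $F-e$ is obtained by deleting the vertices of $e$. We have $Z(F)=Z(F\setminus\{e\})+Z(F-e)$, and so
\begin{equation}\label{lip}
0\le\log Z(F)-\log Z(F\setminus\{e\})\le\log(1+e^{kt})\le kt+1 .
\end{equation}

\begin{definition}
A subgraph $F$ of $G$ is \emph{tame} if it has at most $2m$ edges, every set of at most $\delta n$ vertices meets at most $3k\delta m$ edges, and at most $\delta m$ edges have two or more vertices in common with another edge.
\end{definition}

\noindent Subgraphs of tame hypergraphs are tame.

\begin{lemma}\label{start}
Whp $G$ is tame and $\log Z_{\ell^2}(G)\ge\Lambda-\delta n$.
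\end{lemma}

\begin{proof}
In this proof implicit constants may depend on $\ell$. The first condition of tameness follows from Chernoff's inequality. So does the second: a given set of at most $\delta n$ vertices meets at most $k\delta m+\ell n\le2k\delta m$ edges in expectation, and the probability of error is less than $3^{-n}$ because $D$ is large. The expected number of pairs of edges with two common vertices is $O(1)$, which gives the third.

Replace the content of each global slot of each vertex $v$ by a Poisson$(\rho)$ number of independent $\pi_v$-edges. This can be done by changing at most $\rho^2$ edges per slot in expectation, and it yields a Poisson$(m)$ number of independent $\pi$-edges. Since $\rho^2D^3=1/(k^2D)$, we can couple $G$ with a list $G^*$ of $m$ independent $\pi$-edges so that whp all but $n/D$ of them lie in $G$. By (\ref{lip}) it suffices to show that whp $\log Z_{\ell^2}(G^*)\ge\Lambda-\delta n/2$.

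Put $\gamma=\ell^{-3}$, $j=\lfloor(1-\gamma)n/k\rfloor$ and $x_i=1-ki/n$. Extend the list to an infinite independent sequence and scan it, keeping each edge that is disjoint from those kept before. Let $W_i$ be the uncovered set after $i$ edges are kept. Put
\[
g_v(i)=\pi_v\{e:e\setminus\{v\}\subset W_i\},\qquad \xi_i=\max_{v\in V}|g_v(i)-x_i^{k-1}| .
\]
Suppose that $i<j$ and $\xi_i\le\gamma^{k-1}/2$. The next kept edge contains a given $w\in W_i$ with probability
\[
\frac{kg_w(i)}{\sum_{v\in W_i}g_v(i)}=\frac{k}{x_in}\,(1+O(\xi_i)),
\]
and it contains a given pair with probability $O(n^{-2})$. So the expected change of $g_v$ is $x_{i+1}^{k-1}-x_i^{k-1}+O(\xi_i/n+n^{-2})$, while the actual change is $O(1/n)$. By Azuma's inequality, whp $\xi_i\le n^{-1/3}+O(1/n)\sum_{h<i}\xi_h$ up to and including the first step at which the supposition fails. Gronwall's inequality now gives $\xi_i=O(n^{-1/3})$ for all $i\le j$. Thus $\pi\{e:e\subset W_i\}=x_i^k+o(1)$ for all $i\le j$.

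Given the kept edges, the waiting times between them are independent and geometric. So whp the number of edges scanned to keep $j$ edges is at most
\[
(1+o(1))\frac nk\int_\gamma^1x^{-k}\,dx<\gamma m .
\]
The edges of $G^*$ after the first $\lceil\gamma m\rceil$ are independent of the earlier ones. Hence whp each $W_i$ with $i<j$ contains at least $(1-2\gamma)mx_i^k$ edges of $G^*$.

Given $G^*$ without its order, the procedure picks each edge uniformly among those available. Therefore whp there are at least $\frac12\prod_{i<j}(1-2\gamma)mx_i^k$ ordered matchings of size $j$ in $G^*$. As $\sum_{i<j}\log x_i\ge-n/k$, dividing by $j!$ gives
\[
\log Z_{\ell^2}(G^*)\ge j(\log D+1-3\gamma)-n-\ell^2\gamma n-O(\log n)\ge\Lambda-\delta n/2 .\qedhere
\]
\end{proof}

Call an edge of $F$ \emph{moderate} if its share lies in $[D^{-2},1/2]$. Deleting a moderate edge, while keeping its vertices, at most halves $Z(F)$. The next proof is a version of the entropy bound for matchings \cite{Lu,K1}.

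\begin{lemma}\label{moderate}
Let $t\ge0$. If $F$ is tame and $\log Z(F)\ge\Lambda-6\delta n$, then $F$ has at least $(1-\zeta)m$ moderate global edges.
\end{lemma}

\begin{proof}
Let $F'$ consist of the edges of share at least $D^{-2}$. At most $2n/k$ edges have share above $1/2$, and at most $\ell n$ edges are local. So it is enough to show that $F'$ has more than $(1-\zeta/2)m$ edges. Suppose not.

A random matching of $F$ has at most $2m/D^2\le n/D$ edges outside $F'$ in expectation, and so at most $2n/D$ with probability at least $1/2$. There are $\exp(O(n\log D/D))$ choices for such a set of edges, and every matching has weight at most $1$. Hence for some $j\le n/k$ the number $\Phi$ of matchings of size $j$ in $F'$ satisfies
\begin{equation}\label{phi}
\log\Phi\ge\Lambda-7\delta n .
\end{equation}
Since $\Phi\le(2em/j)^j$ and $D$ is large, this forces $kj>(1-\delta)n$.

Choose one of these matchings $M$ uniformly and list its edges in random order. By tameness all but $3k\delta m+\delta m+j\le4k\delta m$ edges of $F'$ meet $k$ different edges of $M$. Given $M$, such an edge avoids the first $i$ edges of the list with probability at most $(1-i/j)^k$. The next edge of the list must avoid them. By the chain rule for entropy and Jensen's inequality,
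\[
\log(\Phi\, j!)\le\sum_{i<j}\log\Big((1-\zeta/2)m(1-i/j)^k+4k\delta m\Big).
\]
As $\delta\to0$, the integral $\int_0^1\log((1-\zeta/2)x^k+4k\delta)\,dx$ tends to $\log(1-\zeta/2)-k$. It follows that
\[
\log\Phi\le j\big(\log(m/j)-k+1-\zeta/3\big)\le\Lambda-\frac{\zeta n}{3k},
\]
because the middle expression increases with $j$ for $j\le n/k$. This contradicts (\ref{phi}).
\end{proof}

A \emph{prescription} is an event of positive probability stating that certain slots hold certain edges. Conditioned on it, the other slots remain independent and keep their laws. The following analogue of Mecke's formula lets us trade edges of $G$ for independent ones.

\begin{lemma}\label{trade}
Let $U_1,\dots,U_j$ be $\pi$-edges, independent of each other and of $G$. For every function $\psi\ge0$,
\[
\EE\sum_{e_1,\dots,e_j}\psi\big(G\setminus\{e_1,\dots,e_j\},e_1,\dots,e_j\big)\le\Big(\frac m{1-\rho}\Big)^j\,\EE\,\psi(G,U_1,\dots,U_j),
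\]
where the sum is over sequences of distinct global edges of $G$. The same holds conditionally on a prescription, if the sum avoids the prescribed slots.
\end{lemma}

\begin{proof}
Fix $j$ distinct global slots, belonging to $v_1,\dots,v_j$. They contribute $\rho^j\,\EE\psi(G^0,f_1,\dots,f_j)$ to the left side. Here $G^0$ is $G$ conditioned on these slots being empty, and the $f_i$ have laws $\pi_{v_i}$ and are independent of everything else. Replacing $G^0$ by $G$ costs a factor of at most $(1-\rho)^{-j}$. Now sum over the slots, using $\rho D^3\sum_v\pi_v=m\pi$.
\end{proof}

From now until the end of Section \ref{out} we assume that
\begin{equation}\label{range}
\ell^2\le t\le\log^5n,\qquad s=\lfloor t^{1/5}\rfloor,\qquad\tau=\ell s .
\end{equation}
Note that $s\le\log n$ and $s\tau\le t^{9/10}$.

\begin{definition}
$F$ is \emph{flexible} if, with probability at least $1-(b+1)\theta$, independent $\pi$-edges $U_1,\dots,U_b$ are disjoint subsets of $V(F)$ and satisfy $Z(F-U_1-\dots-U_b)\ge e^{-b\tau}Z(F)$.
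\end{definition}

\begin{lemma}\label{flex}
Let $R\subset V$, and condition on a prescription all of whose edges meet $R$. The probability that $G-R$ is tame, has $\log Z(G-R)\ge\Lambda-4\delta n$, and is not flexible is at most $e^{-\theta\tau/3}$.
\end{lemma}

\begin{proof}
For $c>0$ let $A_c(F)$ be the set of edges $U$ of $H$ with $U\subset V(F)$ and $Z(F-U)\ge cZ(F)$. Write $A(F)$ for this set when $c=e^{-\tau}$. For $R'\supset R$ let $\mathcal B(R')$ be the event that $F=G-R'$ is tame, $\log Z(F)\ge\Lambda-5\delta n$, and $\pi(A(F))<1-\theta$. We first show that
\begin{equation}\label{one}
\PP(\mathcal B(R'))\le e^{-\theta\tau/2}.
\end{equation}

Suppose that $\mathcal B(R')$ holds. Put $F_0=F$. For $i=1,\dots,\tau$ choose a global edge $e_i$ that is moderate in $F_{i-1}$, and let $F_i=F_{i-1}\setminus\{e_i\}$. Then $Z(F_i)\ge2^{-\tau}Z(F)$, so Lemma \ref{moderate} applies at every step and gives at least $((1-\zeta)m)^\tau$ sequences. None of them uses a prescribed slot. For each sequence,
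\[
Z(F_i-e_i)=Z(F_{i-1}-e_i)\ge D^{-2}Z(F_{i-1})\ge D^{-2}Z(F_i).
\]
Also $A_{D^{-2}}(F_i)\subset A(F)$, since $Z(F-U)\ge Z(F_i-U)$ and $D^{-2}2^{-\tau}\ge e^{-\tau}$. Therefore
\begin{equation}\label{lucky}
e_i\in A_{D^{-2}}(F_i)\quad\text{and}\quad\pi\big(A_{D^{-2}}(F_i)\big)<1-\theta\qquad\text{for all }i\le\tau .
\end{equation}
Since $F_i$ is obtained from $F_\tau$ by adding $e_{i+1},\dots,e_\tau$, the indicator of (\ref{lucky}) is a function $\psi$ as in Lemma \ref{trade}. When the $e_i$ are independent $\pi$-edges, we expose them in the order $e_\tau,\dots,e_1$ and see that (\ref{lucky}) has probability at most $(1-\theta)^\tau$. So
\[
\PP(\mathcal B(R'))\le\left(\frac{1-\theta}{(1-\zeta)(1-\rho)}\right)^\tau ,
\]
which proves (\ref{one}).

Now take $U_1,\dots,U_b$ as in the definition of flexibility, independent of $G$, and put $R_i=R\cup U_1\cup\dots\cup U_i$. Fix $G$ in the event of the lemma. With probability greater than $(b+1)\theta$ there is a first $i$ with $U_i\notin A(G-R_{i-1})$. For this $i$ the hypergraph $G-R_{i-1}$ is tame and $\log Z(G-R_{i-1})\ge\Lambda-5\delta n$. Hence the probability that a given $i$ is the first and $\mathcal B(R_{i-1})$ does not hold is at most $\theta$. So with probability at least $\theta$, one of $\mathcal B(R_0),\dots,\mathcal B(R_{b-1})$ holds. Averaging over $G$ and using (\ref{one}), we find that the event of the lemma has probability at most $(b/\theta)e^{-\theta\tau/2}\le e^{-\theta\tau/3}$.
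\end{proof}

Let $Y$ be a $k$-set disjoint from $V(F)$. A trial for $Y$ \emph{succeeds in $F$} if its edges are disjoint, the set $X=\bigcup_if_i\setminus Y$ lies in $V(F)$, and $Z(F-X)\ge e^{-b\tau}Z(F)$.

\begin{lemma}\label{success}
If $F$ is flexible, then a trial independent of $F$ succeeds in $F$ with probability at least $a/2$.
\end{lemma}

\begin{proof}
Call a matchable $kb$-set $X$ bad if $X\not\subset V(F)$ or $Z(F-X)<e^{-b\tau}Z(F)$. An ordered perfect matching of $X$ has probability at least $a^bn^{-kb}$ of being $(U_1,\dots,U_b)$. So there are $O(\theta n^{kb})$ bad sets. A trial produces any given $kb$-set with probability $O(n^{-kb})$. By Lemma \ref{host}(b) it succeeds with probability at least $a-O(\theta)\ge a/2$.
\end{proof}

\section{The $C$-out Case}\label{out}

\subsection{Covering $k$ given vertices}

Let $G^+$ be obtained from $G$ by adding $q\tau$ independent $\pi$-edges. We regard each of these as held in a \emph{spare slot}.

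\begin{lemma}\label{cover}
Let $Y_0$ be a $k$-set. The probability that
\begin{equation}\label{badcover}
G\text{ is tame},\qquad\log Z(G-Y_0)\ge\Lambda-3\delta n-q\tau,\qquad Z(G^+)<e^{-t/2}Z(G-Y_0)
\end{equation}
is at most $e^{-\theta\tau/4}$.
\end{lemma}

\begin{proof}
We run a procedure of at most $s$ rounds. It maintains a matching $M$ of $G^+$, a set $Y$ of \emph{holes} disjoint from $V(M)$, and an integer $J\ge0$ with $J\equiv|Y|\pmod k$. We write
\[
R=V(M)\cup Y,\qquad w=e^{-tJ}Z(G-R).
\]
At the start $M=\emptyset$, $Y=Y_0$ and $J=0$. The procedure \emph{finishes} as soon as $|Y|<k$. Then $|Y|\le J$, and adding $M$ to the matchings of $G-R$ shows that
\begin{equation}\label{finish}
Z(G^+)\ge e^{-t|Y|}Z(G-R)\ge w .
\end{equation}

In each round we take the first $k$ holes $y_1,\dots,y_k$ in a fixed order of $V$, and form $\ell$ trials for them. The $j$th trial consists of the edges in the $j$th local slots of $y_1,\dots,y_k$ and those in $q$ spare slots reserved for this round and this $j$. All ties below are broken by a fixed rule.

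\medskip\noindent\textbf{Case 1:} Some trial succeeds in $G-R$.

Add its edges to $M$ and remove $y_1,\dots,y_k$ from $Y$. Then $\log w$ drops by at most $b\tau$.

\medskip\noindent\textbf{Case 2:} No trial succeeds. We call such a round \emph{forced}.

For $i=1,\dots,k$ choose an edge $g_i$ in a local slot of $y_i$ such that $g_i\setminus\{y_i\}$ avoids $R$, the edges $g_1,\dots,g_{i-1}$, and all vertices of degree above $e^\tau$ in $G-R$. If there is no such edge, the procedure is \emph{stuck} and ends. Otherwise let $S=\bigcup_ig_i\setminus R$, a set of size $k(k-1)$. We have
\[
Z(G-R)=\sum_Pe^{-t|S\setminus V(P)|}\,Z\big(G-(R\cup S\cup V(P))\big),
\]
where $P$ runs over the matchings of $G-R$ all of whose edges meet $S$. There are at most $(1+e^\tau)^{k^2}$ terms. Choose $P$ with the largest term. Add $g_1,\dots,g_k$ to $M$, replace $y_1,\dots,y_k$ in $Y$ by the vertices of $V(P)\setminus S$, and increase $J$ by $|S\setminus V(P)|$. Since $k$ divides both $|S|$ and $|V(P)|$, the congruence for $J$ is preserved. Moreover $\log w$ drops by $O(\tau)$.

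\medskip
In $s$ rounds $\log w$ drops by at most $O(s\tau)\le t/2$. Suppose that (\ref{badcover}) holds. By (\ref{finish}) the procedure does not finish. Throughout, $G-R$ is tame and $\log Z(G-R)\ge\log w\ge\Lambda-4\delta n$. Each round removes $k$ holes, and a forced round creates at most $k^3$. So one of the following happens.
\begin{enumerate}
\item At the start of some round $G-R$ is not flexible.
\item The procedure gets stuck.
\item All $s$ rounds are completed, at least $s/k^2$ of them are forced, and $G-R$ is flexible at the start of each.
\end{enumerate}

The choice of $P$ depends on all of $G-R$, so we take a union bound over the possible courses of the procedure. A \emph{record} of length $i$ lists, for each of the first $i$ completed rounds of a possible run, which case occurred, the edges added to $M$, the edges of $P$, and the slots holding these edges. It determines $Y$ and $R$ after each of these rounds. The listed slots are distinct, and all listed edges lie in the last set $R$. Every vertex is in at most one listed edge of $M$ and at most one listed edge from the matchings $P$. To each record we attach the prescription that the listed slots hold the listed edges.

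Extend a record by one round in all possible ways, and add up the probabilities of the resulting prescriptions. Case 1 multiplies the probability of the old prescription by at most $\ell$. In Case 2 the choice of $g_1,\dots,g_k$ contributes a factor of at most $\ell^k$. The choice of $P$ contributes at most $(1+O(D))^{k^2}$, because $P$ has at most $k^2$ edges and the expected number of edges of $G$ meeting a given set $S$ is $O(D)$. Hence the probabilities of the prescriptions of all records of length at most $s$ sum to at most $\ell^{O(s)}$. We now condition on one of these prescriptions and bound the three possibilities.

\medskip
1. The probability that the last $G-R$ is tame, has $\log Z(G-R)\ge\Lambda-4\delta n$ and is not flexible is at most $e^{-\theta\tau/3}$, by Lemma \ref{flex}.

\medskip
2. Each current hole has at least $\ell-1$ unlisted local slots. They are independent of $G-R$, since the hole lies in $R$. If $G-R$ is tame, at most $2Dne^{-\tau}$ of its vertices have degree above $e^\tau$. Also $|R|=O(s)$. So the edge in one of these slots is unsuitable as $g_i$ with probability $O(s/n+De^{-\tau})\le e^{-s/2}$. The probability that $G-R$ is tame and the next round gets stuck is therefore at most $ke^{-(\ell-1)s/2}\le e^{-\theta\tau/3}$.

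\medskip
3. Suppose that the record has length $s$ and at least $s/k^2$ forced rounds. Let $R_i$ be the set $R$ at the start of round $i$. In a forced round $i$, at least $\ell-2k$ trials involve no listed slot. Let $\mathcal E_i$ be the event that $G-R_i$ is flexible and none of these trials succeeds in it. Their slots are spare slots or belong to vertices of $R_i$, and they are not used in the trials of later rounds. So they affect neither $G-R_i$ nor any $\mathcal E_{i'}$ with $i'>i$. By Lemma \ref{success}, conditionally on all other slots, $\mathcal E_i$ has probability at most $(1-a/2)^{\ell-2k}$. Applying this to the forced rounds in increasing order, we see that all the events $\mathcal E_i$ hold with probability at most
\[
(1-a/2)^{(\ell-2k)s/k^2}\le e^{-\theta\tau/3}.
\]

Thus (\ref{badcover}) has probability at most $3\ell^{O(s)}e^{-\theta\ell s/3}\le e^{-\theta\tau/4}$.
\end{proof}

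Next we dispense with the spare edges. Let $\mathcal G_t$ be the event that $G$ is tame and $\log Z_t(G)\ge\Lambda-3\delta n$.

\begin{lemma}\label{tail}
For every $k$-set $Y$, the probability that $\mathcal G_t$ holds and $Z(G-Y)>e^tZ(G)$ is at most $e^{-2ks}$.
\end{lemma}

\begin{proof}
Suppose that this event holds. By Lemma \ref{moderate} there are at least $((1-\zeta)m)^{q\tau}$ ways to delete $q\tau$ global edges from $G-Y$ one after another so that each is moderate when it is deleted. Let $G'$ be $G$ without these edges. Then $G'$ is tame and $Z(G'-Y)\ge2^{-q\tau}Z(G-Y)$. As $q\tau\le t/2$, statement (\ref{badcover}) holds with $G'$, $G$ and $Y$ in place of $G$, $G^+$ and $Y_0$. By Lemmas \ref{trade} and \ref{cover} our event has probability at most
\[
\big((1-\zeta)(1-\rho)\big)^{-q\tau}e^{-\theta\tau/4}\le e^{-\theta\tau/5}\le e^{-2ks}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{main}(i)}

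Let $u$ be the number of vertices missed by a random matching of $G$. Write $\langle\cdot\rangle_t$ for the average over this matching, with $G$ fixed. A $k$-set $Y$ is entirely missed with probability $e^{-kt}Z(G-Y)/Z(G)$. This is at most $1$, and it is at most $e^{-t}$ unless $Z(G-Y)>e^tZ(G)$. Lemma \ref{tail} gives
\[
\EE\left[\mathbf 1_{\mathcal G_t}\left\langle\binom uk\right\rangle_t\right]\le\binom nk\big(e^{-t}+e^{-2ks}\big)\le n^ke^{-2ks}.
\]
Since $k$ divides $u$, we have $\binom uk\ge(u/k)^k$. By Jensen's inequality, for all $t$ in the range (\ref{range}),
\begin{equation}\label{holes}
\EE\big[\mathbf 1_{\mathcal G_t}\langle u\rangle_t\big]\le kne^{-2s}\le kn\exp(2-2t^{1/5}).
\end{equation}

Put $\varphi(t)=\log Z_t(G)$ and $t^*=\log^5n$. Note that $\varphi'(t)=-\langle u\rangle_t$. By Lemma \ref{start}, whp $G$ is tame and $\varphi(\ell^2)\ge\Lambda-\delta n$. If in addition $\varphi(t^*)<\Lambda-2\delta n$, then $\varphi$ drops by at least $\delta n$ while $\mathcal G_t$ holds, that is,
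\[
\int_{\ell^2}^{t^*}\mathbf 1_{\mathcal G_t}\langle u\rangle_t\,dt\ge\delta n .
\]
By (\ref{holes}) this integral has expectation at most $\delta n/4$, as $\ell$ is large. Hence $\varphi(t^*)\ge\Lambda-2\delta n$ with probability at least $1/2$.

There are $Cn$ independent slots, and by (\ref{lip}) each of them affects $\varphi(t^*)$ by $O(\log^5n)$. McDiarmid's inequality shows that whp $\varphi(t^*)\ge\Lambda-3\delta n$. So $\mathcal G_{t^*}$ holds whp. If $G$ has no perfect matching, then $\langle u\rangle_{t^*}\ge k$. By (\ref{holes}), the probability that this happens together with $\mathcal G_{t^*}$ is at most $e^2/n$. Thus whp $G$ has a perfect matching. \qed

\section{The Hitting Time Case}\label{hit}

\subsection{Proof of Theorem \ref{main}(ii)}

We first cover a small set of exceptional vertices, and then find a $C$-out subgraph on the rest. Let $C$ be the constant of part (i) for $\varepsilon/2$, and put
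\[
\beta=\frac{\varepsilon}{8k},\qquad K=\lceil1/\beta\rceil,\qquad L=C+4K .
\]

Give each pair $(v,e)$ with $v\in e\in E(H)$ an independent exponential clock of rate $1/k$. An edge appears when the first of its $k$ clocks rings, so the edges appear in uniformly random order. Let $H(x)$ consist of the edges present at time $x$, and let $T$ be the first time at which no vertex is isolated. Then $H_{\rm hit}=H(T)$. Define $x_0$ and $x_1$ by
\[
\sum_ve^{-x_0\deg(v)}=\log n,\qquad x_1=\frac{2\log n}{\varepsilon n^{k-1}} .
\]
Then $\log n/(2n^{k-1})\le x_0\le x_1$. Two vertices lie together in at most $n^{k-2}$ edges. So the first and second moments of the number of isolated vertices show that whp $x_0<T\le x_1$.

Call $v$ \emph{exceptional} if fewer than $L$ of the clocks $(v,e)$ ring by time $x_0$, and let $B$ be the set of exceptional vertices. Vertices are exceptional independently, each with probability at most $n^{-2\beta}$. So whp $|B|\le n^{1-\beta}$. Call $v\in B$ \emph{strongly exceptional} if its degree in $H(x_0)$ is at most $2kK$. Call two distinct vertices \emph{close} if they lie in one edge, or in two intersecting edges, of $H(x_1)$. We claim that whp
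\begin{enumerate}
\item[(a)] no pair of vertices lies in three edges of $H(x_1)$;
\item[(b)] every vertex is close to fewer than $K$ exceptional vertices;
\item[(c)] no two strongly exceptional vertices are close.
\end{enumerate}

Statement (a) fails with probability $O(n^2(\log n/n)^3)$. If (b) fails, some connected subgraph of $H(x_1)$ with at most $2K$ edges contains $K$ exceptional vertices. The expected number of connected subgraphs of this size is $n\log^{O(1)}n$. Being exceptional is increasing in the clock values, while the presence of an edge is decreasing. By Harris' inequality (b) fails with probability at most $n^{1-2\beta K}\log^{O(1)}n=o(1)$.

For (c), if $u$ and $v$ are both strongly exceptional then at most $4kK$ edges meeting $\{u,v\}$ are present at time $x_0$. This has probability at most $e^{-x_0(\deg(u)+\deg(v))}\log^{O(1)}n$, and these bounds sum to $\log^{O(1)}n$ over all pairs. A given pair is close with probability $O(\log^2n/n)$. Another use of Harris' inequality gives (c).

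Assume these properties. For each strongly exceptional vertex take an edge of $H(T)$ containing it. By (c) these edges are disjoint. Then cover the other vertices of $B$ one at a time. When we reach an uncovered $v\in B$, fewer than $K$ of the edges chosen so far meet an edge of $H(x_0)$ at $v$, by (b). By (a) they rule out at most $2kK$ of these edges, so one remains. Thus whp $H(T)$ has a matching $M_0$ that covers $B$ and all of whose edges meet $B$.

We need to choose $M_0$ without looking at the other edges. For each $v$, list the edges at $v$ in the order in which the clocks $(v,e)$ ring. The lists are uniform, and they are independent of each other and of the sorted ringing times. Expose the sorted ringing times, which determine $B$. Then expose, in every list, the entries that meet $B$ and their positions. This determines when each edge meeting $B$ appears, and hence the first time $T_B$ at which no vertex of $B$ is isolated. Whp $T_B=T$, because $T>x_0$ and no vertex outside $B$ is isolated at time $x_0$. So whp we can choose $M_0\subset H(T_B)$ as a function of the exposed information. Finally expose the entries that meet $V(M_0)$ and their positions.

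Both $B$ and $V(M_0)$ have size $O(n^{1-\beta})$. So in each of the last two exposures, for a given vertex outside the set in question, the probability that at least $2K$ of the first $L$ entries of its list are newly exposed is $O(n^{-2\beta K})=O(n^{-2})$. Hence whp, for every vertex of $H'=H-V(M_0)$, the first $C$ edges of $H'$ in its list are among its first $L$ entries. All of these are present at time $x_0$.

Conditionally on everything exposed, the remaining entries of the lists are still in independent uniform orders. So these first $C$ edges form a copy of $H'(C\text{-out})$. Since $H'$ is $\varepsilon/2$-resilient, part (i) shows that whp they contain a perfect matching of $H'$. Together with $M_0$ this is a perfect matching of $H(T)$. \qed

\subsection{Proofs of Theorem \ref{dirac} and Corollary \ref{cliques}}

Let $H$ be as in Theorem \ref{dirac}, and let $r\in k\mathbb Z$ be a large constant. Consider a random $r$-set containing a given vertex. By McDiarmid's inequality and a union bound over its $d$-subsets, it spans a $k$-graph with minimum $d$-degree at least $(\mu_d(k)+\varepsilon/2)\binom{r-d}{k-d}$, except with probability $r^de^{-\Omega(r)}+o(1)\le1/(4r)$. Such a set is matchable by the definition of $\mu_d(k)$. Lemma \ref{sampling} and Theorem \ref{main}(ii) give Theorem \ref{dirac}. \qed

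\medskip
Now let $\Gamma$ and $H$ be as in Corollary \ref{cliques}. In the same way, a random $r$-set through a given vertex spans a subgraph of $\Gamma$ with minimum degree at least $(1-1/k)r$, except with probability at most $1/(4r)$. Such a subgraph has a $K_k$-factor by the Hajnal--Szemer\'edi theorem \cite{HS}. So $H$ is $\Omega(1)$-resilient. Writing $p^*=p^*(H)$, we have $p^*\deg(v)=\Theta(\log n)$ for every $v$, and therefore
\[
\sum_ve^{-(1+\eta/2)p^*\deg(v)}\to0,\qquad\sum_ve^{-(1-\eta)p^*\deg(v)}\to\infty .
\]
By monotonicity we may assume that $\eta<1$ and $p^{\binom k2}=(1\pm\eta)p^*$, so that $p=n^{-2/k+o(1)}$.

For the plus sign, take the coupling of Lemma \ref{coupling}. Intersect the random graph with $\Gamma$ and the random $k$-graph with $H$. Whp the resulting subgraph of $H$ has no isolated vertex, and hence has a perfect matching by Theorem \ref{main}(ii). This matching is a $K_k$-factor of $\Gamma_p$.

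For the minus sign, put $z_v=e^{-(1-\eta)p^*\deg(v)}$. By Harris' inequality $v$ lies in no $k$-clique of $\Gamma_p$ with probability at least $(1-o(1))z_v$. For two vertices $u,v$ and $2\le j<k$, the expected number of pairs of $k$-cliques that meet $\{u,v\}$ and have exactly $j$ common vertices is
\[
O\Big(n^{2k-j-1}p^{2\binom k2-\binom j2}\Big)\le n^{-(j-1)(1-j/k)+o(1)}=o(1).
\]
By Janson's inequality, neither $u$ nor $v$ lies in a $k$-clique with probability at most $(1+o(1))z_uz_v$. Chebyshev's inequality shows that whp some vertex lies in no $k$-clique. \qed

{\small
\begin{thebibliography}{99}
\bibitem{ABC} P. Allen, J. B\"ottcher, J. Corsten, E. Davies, M. Jenssen, P. Morris, B. Roberts and J. Skokan, A robust Corr\'adi--Hajnal theorem, \emph{Random Structures Algorithms} 65 (2024).
\bibitem{DH} D. E. Daykin and R. H\"aggkvist, Degrees giving independent edges in a hypergraph, \emph{Bull. Austral. Math. Soc.} 23 (1981).
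\bibitem{DK} P. Devlin and J. Kahn, Perfect fractional matchings in $k$-out hypergraphs, \emph{Electron. J. Combin.} 24 (2017).
\bibitem{Exact} \emph{Exact minimum $d$-degree thresholds for hypergraph perfect matchings}, arXiv:2608.21347.
\bibitem{FKNP} K. Frankston, J. Kahn, B. Narayanan and J. Park, Thresholds versus fractional expectation-thresholds, \emph{Ann. of Math.} 194 (2021).
\bibitem{FHW} W. Fu, Y. Han, G. Wang, J. Yan, P. Zhang and Z. Zhou, Sharp small-deviation inequalities for sums of independent nonnegative random variables, arXiv:2607.23980.
\bibitem{HS} A. Hajnal and E. Szemer\'edi, Proof of a conjecture of P. Erd\H os, in \emph{Combinatorial Theory and its Applications II}, North-Holland, 1970.
\bibitem{HPS} H. H\`an, Y. Person and M. Schacht, On perfect matchings in uniform hypergraphs with large minimum vertex degree, \emph{SIAM J. Discrete Math.} 23 (2009).
\bibitem{Han} J. Han, Decision problem for perfect matchings in dense $k$-uniform hypergraphs, \emph{Trans. Amer. Math. Soc.} 369 (2017).
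\bibitem{He} A. Heckel, Random triangles in random graphs, \emph{Random Structures Algorithms} 59 (2021).
\bibitem{JLR} S. Janson, T. \L uczak and A. Ruci\'nski, \emph{Random Graphs}, Wiley, 2000.
\bibitem{JKV} A. Johansson, J. Kahn and V. Vu, Factors in random graphs, \emph{Random Structures Algorithms} 33 (2008).
\bibitem{TJ} T. Johansson, On Hamilton cycles in Erd\H os--R\'enyi subgraphs of large graphs, \emph{Random Structures Algorithms} 57 (2020).
\bibitem{K1} J. Kahn, Asymptotics for Shamir's problem, \emph{Adv. Math.} 422 (2023).
\bibitem{K2} J. Kahn, Hitting times for Shamir's problem, \emph{Trans. Amer. Math. Soc.} 375 (2022).
\b\bibitem{KKKOP} D. Y. Kang, T. Kelly, D. K\"uhn, D. Osthus and V. Pfenninger, Perfect matchings in random sparsifications of Dirac hypergraphs, \emph{Combinatorica} 44 (2024).
\bibitem{KM} P. Keevash and R. Mycroft, A geometric theory for hypergraph matching, \emph{Mem. Amer. Math. Soc.} 233 (2015).
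\bibitem{Khan} I. Khan, Perfect matchings in 4-uniform hypergraphs, \emph{J. Combin. Theory Ser. B} 116 (2016); arXiv:1101.5675.
\bibitem{La} R. Lang, Tiling dense hypergraphs, preprint, 2023.
\bibitem{LM} A. Lo and K. Markstr\"om, $F$-factors in hypergraphs via absorption, \emph{Graphs Combin.} 31 (2015).
\bibitem{Lu} Z. Luria, New bounds on the number of $n$-queens configurations, preprint, 2017.
\bibitem{MS} A. Milojevi\'c and B. Sudakov, Perfect matchings in hypergraphs and Feige's inequality, arXiv:2610.10380.
\bibitem{NW} Z. Nie and J. Wei, On Feige's conjecture, arXiv:2607.24528.
\bibitem{PSSS} H. T. Pham, A. Sah, M. Sawhney and M. Simkin, A toolkit for robust thresholds, preprint, 2022.
\bibitem{Ri} O. Riordan, Random cliques in random graphs and sharp thresholds for $F$-factors, \emph{Random Structures Algorithms} 61 (2022).
\bibitem{RRS} V. R\"odl, A. Ruci\'nski and E. Szemer\'edi, Perfect matchings in large uniform hypergraphs with large minimum collective degree, \emph{J. Combin. Theory Ser. A} 116 (2009).
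\end{thebibliography}
}

\end{document}
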